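# The section conjecture for the Nori fundamental gerbe in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borne and Vistoli extended Grothendieck's section conjecture to arbitrary characteristic by replacing the étale fundamental group with the Nori fundamental gerbe. We prove their conjecture for every non-isotrivial curve of genus at least 2 over every finitely generated field of characteristic $p>0$, in particular over every global function field. We prove the same statement over $\mathbb F_q(\!(t)\!)$. The hypothesis is sharp: for an isotrivial curve, the conjecture fails over a finite extension of the base field.

## 1. Introduction

A *hyperbolic curve* will mean a smooth, proper, geometrically connected curve of genus $g\ge2$. Grothendieck's section conjecture predicts that the rational points of such a curve $X$, over a finitely generated extension $k$ of $\mathbb Q$, correspond to the conjugacy classes of sections of $\pi_1(X)\to\operatorname{Gal}(k^{\rm sep}/k)$.

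In characteristic $p$, the étale fundamental group cannot distinguish $k$ from its perfect closure $k^{\rm perf}$. Purely inseparable points therefore also give sections. Borne and Vistoli proposed using the *Nori fundamental gerbe* $X\to\Pi_{X/k}$ instead. This is the profinite gerbe through which every morphism from $X$ to a finite $k$-stack factors uniquely. It accounts for torsors under all finite group schemes. We call the objects of $\Pi_{X/k}(k)$ *sections*, and write $s_x$ for the section defined by $x\in X(k)$.

**Conjecture** ([BV, Conjecture 9.8]). *If $X$ is a hyperbolic curve over a finitely generated field $k$, then $x\mapsto s_x$ is a bijection from $X(k)$ to the set of isomorphism classes of sections.*

In characteristic zero this is Grothendieck's conjecture. From now on, fields have characteristic $p>0$.

### Results

Let $k_X\subset k$ be the residue field of the moduli point of $X$ in the coarse moduli scheme $M_g$ over $\mathbb F_p$. The curve is *isotrivial* if $k_X$ is finite, that is, if $X_{\bar k}$ can be defined over $\overline{\mathbb F}_p$.

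**Theorem A.** *Let $k$ be finitely generated over $\mathbb F_p$, or let $k=\mathbb F_q(\!(t)\!)$. For every non-isotrivial hyperbolic curve $X/k$, the functor*
$$X(k)\longrightarrow\Pi_{X/k}(k)$$
*is an equivalence. That is, every section is isomorphic to $s_x$ for a unique $x\in X(k)$, by a unique isomorphism.*

By Tannaka duality [BV, Theorem 7.9], this says that every $k$-valued fibre functor on the essentially finite vector bundles of $X$ is the fibre at a unique rational point.

We deduce Theorem A from a statement that asks very little of the field. Put $k^{p^\infty}=\bigcap_n k^{p^n}$.

**Theorem B.** *Suppose that $[k:k^p]=p$ and $\operatorname{Br}(k)[p]\ne0$. If $X/k$ is a hyperbolic curve with $k_X\not\subset k^{p^\infty}$, then $X(k)\to\Pi_{X/k}(k)$ is an equivalence.*

**Theorem C.** *If $k$ is finitely generated and $X/k$ is an isotrivial hyperbolic curve, then over some finite extension of $k$ there is a section that does not come from a rational point.*

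Thus, in positive characteristic, the conjecture holds for $X$ over all finite extensions of $k$ if and only if $X$ is non-isotrivial. We make no claim about characteristic zero, or about étale sections that do not lift to the Nori gerbe.

### Previous work

Injectivity in the conjecture is proved in [BV, §9]. The new assertion is surjectivity.

In positive characteristic, the étale section conjecture is known for certain generic curves, by Watanabe [W] and Li–Litt–Salter–Srinivasan [LLSS]. For arbitrary non-isotrivial curves over global function fields, the strongest related result I know is due to Creutz and Voloch [CV], building on work of Poonen–Voloch and Rössler. It says that the Brauer–Manin set equals $X(k)$. That theorem starts from an adelic point, and a section was not known to supply even one local point.

In characteristic zero, the results over $p$-adic fields include Koenigsmann's birational theorem [K], the valuative theorem of Pop–Stix [PS], and Bresciani's theorem for the toric fundamental group [Br]. A recent preprint of OpenAI [O] gives a proof of the $p$-adic section conjecture, together with cases over number fields under a finite descent hypothesis. Luo and Watanabe treat generic pointed curves [LW]. None of these results is used here.

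To my knowledge, Theorem A was not previously known over any global or local field of characteristic $p$.

### Method

The guiding idea comes from Dittmann's characterisation of $\mathbb F_q(\!(t)\!)$ [D]. There, the information at $p$ that Galois theory misses is supplied by $\operatorname{Br}(k)[p]$ and $k^\times/k^{\times p}$. When $[k:k^p]=p$, this information determines the field itself, through the classes of the elements $1+tz^p$.

A section gives a pro-finite cover $\tilde X\to X$, on which we must find a rational point. We show in turn that:

1. The residue field at the generic point of $\tilde X$ is perfect.
2. A nonzero class in $\operatorname{Br}(k)[p]$ nevertheless forces some residue field $L$ of $\tilde X$ not to contain $k^{1/p}$.
3. The map $k^\times\to L^\times/L^{\times p}$ is surjective.

Dittmann's argument with $1+tz^p$ then gives $L=k$.

Step 1 adapts the Frobenius descent used for the Mordell conjecture in characteristic $p$ by Voloch, Abramovich–Voloch and Buium–Voloch [V, AV, BuV]; compare [CV, §2]. Studying a section through the covers to which it lifts is a standard method, going back to Nakamura and Tamagawa.

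Cohomology is fppf cohomology unless stated otherwise.

## 2. Towers

Let $Y$ be a proper $k$-scheme with $H^0(Y,\mathcal O)=k$. Its Picard functor $\mathbf{Pic}_Y$ is a group scheme locally of finite type [BLR, §8.2], and $\operatorname{Pic}(Y)$ injects into $\mathbf{Pic}_Y(k)$.

Let $G$ be a finite commutative $k$-group scheme with Cartier dual $G^D$. The first higher direct image of $G$ along $Y\to\operatorname{Spec}k$ is $\underline{\operatorname{Hom}}(G^D,\mathbf{Pic}_Y)$ [R, Proposition 6.2.1]. The Leray spectral sequence gives an exact sequence, functorial in $Y$:
$$0\to H^1(k,G)\to H^1(Y,G)\to\operatorname{Hom}(G^D,\mathbf{Pic}_Y)\to H^2(k,G)\to H^2(Y,G).\tag{1}$$

**Definition 2.1.** A *tower* over a hyperbolic curve $X/k$ is an inverse system $(Y_i)$ of $X$-schemes, indexed by a directed set, such that:

- **(T1)** Each $Y_i\to X$ is a torsor under a finite $k$-group scheme $G_i$, and $H^0(Y_i,\mathcal O)=k$.
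- **(T2)** Every finite subgroup scheme of $\mathbf{Pic}_{Y_i}$ maps to zero in $\mathbf{Pic}_{Y_j}$ for some $j\ge i$.

We write $\tilde X=\varprojlim Y_i$.

The $Y_i$ need not be reduced. The quotient $C_i=Y_i/G_i^0$ is a geometrically connected étale cover of $X$, and $Y_i\to C_i$ is a universal homeomorphism. Hence the $Y_i$ are geometrically irreducible projective curves, and the transition maps are finite and surjective. In particular, $\tilde X$ is irreducible.

**Lemma 2.2.** *For every section $s$, the fibre $X\times_{\Pi_{X/k},s}\operatorname{Spec}k$ is the limit $\tilde X$ of a tower.*

*Proof.* The section identifies $\Pi_{X/k}$ with $B\pi$, where $\pi=\underline{\operatorname{Aut}}(s)$ is a profinite group scheme. The fibre $\tilde X$ is a $\pi$-torsor over $X$. Let $G_i=\pi/\pi_i$ run through the finite quotients of $\pi$, and let $Y_i$ be the induced $G_i$-torsor.

Since $\pi\to G_i$ is surjective, $Y_i$ is *Nori-reduced*: the map $X\to BG_i$ factors through no faithful morphism of finite gerbes other than an equivalence.

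We use the following case of a theorem of Antei–Biswas–Emsalem–Tonini–Zhang [ABETZ, Theorem I(3)]. If $Y\to X$ is a Nori-reduced torsor under a finite group scheme $G$, and $X$ is proper, geometrically connected and geometrically reduced, then $H^0(Y,\mathcal O)=k$. Moreover, $Y$ has a Nori fundamental gerbe, equal to $\Pi_{X/k}\times_{BG}\operatorname{Spec}k$.

This gives (T1) and $\Pi_{Y_i/k}=B\pi_i$. Thus every morphism from $Y_i$ to a finite gerbe $\Gamma$ factors through $B\pi_i$. Its restriction to $\tilde X$ therefore comes from an object of $\Gamma(k)$.

Let $H\subset\mathbf{Pic}_{Y_i}$ be a finite subgroup scheme, and put $G=H^D$. Applying the last observation to gerbes banded by $G$ shows that $H^2(k,G)\to H^2(Y_i,G)$ is injective. By (1), the inclusion of $H$ comes from a $G$-torsor on $Y_i$.

Applying the observation to $BG$ shows that, on $\tilde X$, this torsor comes from $k$. By finite presentation the same holds on some $Y_j$. Then $H\to\mathbf{Pic}_{Y_j}$ is zero by (1). ∎

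For this tower, $\tilde X(k)$ is the set of pairs consisting of a point $x\in X(k)$ and an isomorphism $s_x\cong s$. **Theorems A and B therefore follow if, under their hypotheses, every tower has exactly one $k$-point.**

**Lemma 2.3.** *The base change of a tower along an algebraic field extension is a tower.*

*Proof.* Condition (T1) is preserved. For (T2), put $Q=\mathbf{Pic}_{Y_i}$. It suffices to show that every finite subgroup scheme of $Q_{\bar k}$ lies in one defined over $k$.

The sum of its finitely many conjugates under $\operatorname{Gal}(\bar k/k^{\rm perf})$ is finite and descends to $k^{\rm perf}$. It therefore descends to a subgroup scheme $H_1$ over some $k^{1/p^r}$. The Frobenius twist $H_1^{(p^r)}$ descends to a subgroup scheme of $Q^{(p^r)}$ over $k$. Its inverse image under the finite morphism $F^r:Q\to Q^{(p^r)}$ is the required subgroup scheme. ∎

**Lemma 2.4.** *Every tower has the following properties.*

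**(a)** $\operatorname{Pic}(\tilde X)[p]=0$.

**(b)** *The maps $H^2(k,\mu_p)\to H^2(Y_i,\mu_p)$ are injective.*

**(c)** *Let $\phi:Y_i\to A$ be a morphism to an abelian variety over $k$, let $E/k$ be a field extension, and let $y,y'\in\tilde X(E)$. Then $\phi(y)-\phi(y')\in nA(E)$ for every $n\ge1$. If $k$ is separably closed, then also $\phi(y)\in A(k)+nA(E)$.*

*Proof.* (a) We have $\operatorname{Pic}(\tilde X)=\varinjlim\operatorname{Pic}(Y_i)$. A $p$-torsion class comes from a $p$-torsion class on some $Y_i$, which is killed further up the tower by (T2).

(b) By (1), a class in the kernel comes from a homomorphism $\mathbb Z/p\to\mathbf{Pic}_{Y_i}$. This homomorphism becomes zero on some $Y_j$. The class is then zero by functoriality of (1).

(c) Pull back the $A[n]$-torsor $n:A\to A$ along $\phi$. By (1) and (T2), on some $Y_j$ this torsor comes from a class $c\in H^1(k,A[n])$. The injective Kummer map
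$$A(E)/nA(E)\longrightarrow H^1(E,A[n])$$
thus sends both $\phi(y)$ and $\phi(y')$ to $c_E$. If $k$ is separably closed, then $H^1(k,A)=0$, so $c$ comes from $A(k)$. ∎

## 3. The generic point of a tower

The first lemma is classical in substance; compare [MD].

**Lemma 3.1.** *Let $X$ be a hyperbolic curve with canonical bundle $\omega$. If an extension $0\to\mathcal O_X\to\mathcal E\to\omega\to0$ splits after pullback along a finite surjection $\nu:C\to X$, then it splits.*

*Proof.* We may assume that the base field is algebraically closed. After replacing $C$ by a further cover of $X$, we may assume that $C$ is normal and integral, and that $\nu$ is a generically Galois cover followed by a power $F^r$ of the absolute Frobenius of $X$.

The splitting on $C$ is unique, because $\nu^*\omega^{-1}$ has negative degree. It is therefore Galois invariant, and descends to a splitting of $F^{r*}\mathcal E$.

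It remains to show that $F^*:H^1(X,N^{-1})\to H^1(X,N^{-p})$ is injective for $N=\omega^{p^m}$, $m\ge0$. Put $\mathcal B=F_*\mathcal O_X/\mathcal O_X$, which embeds in $F_*\omega$ by the differential. The kernel in question is a quotient of
$$H^0(X,\mathcal B\otimes N^{-1})\subset H^0(X,\omega\otimes N^{-p})=0.\qquad∎$$

For a hyperbolic curve $X$, write $J=\mathbf{Pic}^0_X$ and $P=\mathbf{Pic}^1_X$. We regard $X$ as a closed subscheme of the $J$-torsor $P$.

**Lemma 3.2.** *Let $\ell\subset E$ be fields with $[\ell:\ell^p]=p$ and $\ell\cap E^p=\ell^p$. Let $X/\ell$ be a hyperbolic curve, and let $\xi\in X(E)$ lie over its generic point. Suppose that*
$$\xi\in P(\ell)+p^nJ(E)\qquad\text{for all }n\ge1.$$
*Then $X$ can be defined over $\ell^{p^n}$ for every $n$.*

*Proof.* We construct a model $X_1$ over $\ell^p$ such that $(\ell^p,E^p,X_1,\xi)$ satisfies the same hypotheses. Induction then proves the lemma.

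Choose $t\in\ell\setminus\ell^p$. Since $t\notin E^p$, there is a derivation $\partial$ of $E$ with $\partial t=1$. Write $\xi=a+pb$ with $a\in P(\ell)$ and $b\in J(E)$.

*Descent of the curve.* The morphism $\psi:J\to P$, $z\mapsto a+pz$, is finite. So $b$ is defined over a finite extension of $\ell(X)$ inside $E$. Let $\nu:C\to X$ be the normalisation of $X$ in this extension. Then $b$ extends to a morphism $C\to J$ with $\psi\circ b=\nu$.

Take $c\in C$ and $f\in\mathcal O_{X,\nu(c)}$, and lift $f$ to a local function on $P$. Since $\psi$ factors through the relative Frobenius of $J$, we obtain an identity in $E$ of the form
$$f=\sum_{r=0}^{p-1}t^rg_r^p,\qquad g_r\in\mathcal O_{C,c}.$$
Hence $\partial f\in\mathcal O_{C,c}$. Thus $\partial$ defines a map $\nu^*\Omega_{X/\mathbb F_p}\to\mathcal O_C$ sending $dt$ to $1$. This splits the pullback of
$$0\to\mathcal O_X\,dt\to\Omega_{X/\mathbb F_p}\to\omega\to0.$$

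By Lemma 3.1, there is a derivation $D$ of $\mathcal O_X$ with $Dt=1$. The derivation $D^p$ vanishes on $\ell$, so it is a global vector field on $X$. It is zero because $g\ge2$. Taylor's formula now gives
$$\mathcal O_X=\bigoplus_{r=0}^{p-1}t^r\ker D.$$
Thus $\ker D$ is the structure sheaf of a curve $X_1/\ell^p$ with $X_1\otimes_{\ell^p}\ell=X$. Let $J_1$ and $P_1$ be the corresponding models of $J$ and $P$.

*Descent of the point.* A derivation $\delta$ of $E$ gives an $\ell^p$-algebra map $E\to E[\epsilon]/(\epsilon^2)$, $e\mapsto e+\epsilon\delta(e)$. For $z$ in $P_1(E)$ or $J_1(E)$, let $z^\delta$ be its image under this map, and put
$$\lambda_\delta(z)=z^\delta-z\in\operatorname{Lie}(J)\otimes_\ell E.$$
This is the tangent vector $f\mapsto\delta(f(z))$, translated to the origin.

The maps $\lambda_\delta$ are compatible with addition, so they kill $pJ_1(E)$. The common kernel of all derivations of $E$ is $E^p$. Hence $z$ is defined over $E^p$ if and only if all $\lambda_\delta(z)$ vanish. In particular, $pJ_1(E)\subset J_1(E^p)$.

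Put $v=\lambda_\partial(a)\in\operatorname{Lie}(J)$. Every derivation $\delta$ agrees with $\delta(t)\partial$ on $\ell$. Therefore
$$\lambda_\delta(\xi)=\lambda_\delta(a)=\delta(t)v.$$
In particular, $v=\lambda_\partial(\xi)$ is tangent to $X$ at $\xi$.

If $v\ne0$, the Gauss map of $X\subset P$ sends the generic point to the $\ell$-point $[v]$, and so is constant. But this Gauss map is the canonical map of $X$, which is nonconstant for $g\ge2$. Hence $v=0$ and $\xi\in X_1(E^p)$.

Finally, write $\xi=a_n+p^{n+1}b_n$ with $a_n\in P(\ell)$ and $b_n\in J(E)$. Then $pb_n\in J_1(E^p)$, so
$$a_n\in P_1(\ell)\cap P_1(E^p)=P_1(\ell^p).$$
Thus $\xi\in P_1(\ell^p)+p^nJ_1(E^p)$ for every $n$. The hypotheses on the fields are preserved by Frobenius, and $\xi$ lies over the generic point of $X_1$. ∎

**Proposition 3.3.** *Suppose that $[k:k^p]=p$ and $k_X\not\subset k^{p^\infty}$. For every tower over $X$, the residue field $M$ at the generic point of $\tilde X$ is perfect.*

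*Proof.* Let $E$ be a separable closure of $M$, and let $\ell$ be the algebraic closure of $k$ in $E$. Then $\ell$ contains $k^{\rm sep}$, and $\ell\cap E^p=\ell^p$. The inclusion $M\subset E$ gives an $E$-point of $\tilde X_\ell$. Its image $\xi$ lies over the generic point of $X_\ell$.

Choose $x_0\in X(\ell)$. Apply Lemmas 2.3 and 2.4(c) to the map $x\mapsto x-x_0$ from $X_\ell$ to its Jacobian. We get
$$\xi\in P(\ell)+p^nJ(E)\qquad\text{for all }n.\tag{2}$$

Since $[k:k^p]=p$, the field $\ell$ is either $\bar k$ or $(k^{\rm sep})^{1/p^m}$ for some $m\ge0$. In the latter case Lemma 3.2 applies, and gives
$$k_X\subset k\cap\bigcap_n\ell^{p^n}=k\cap\bigcap_n(k^{\rm sep})^{p^n}=k^{p^\infty}.$$
This is excluded, so $\ell=\bar k$.

Multiplication by $p^n$ on $J$ factors through the $n$-th relative Frobenius. Hence (2) gives $k(X)\subset\ell E^{p^n}=E^{p^n}$ for every $n$. So $E$ is an algebraic extension of $k(X)^{\rm perf}$, and is perfect. Since $E/M$ is separable, $M^p=M\cap E^p=M$. ∎

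## 4. The rational point: proof of Theorem B

**Lemma 4.1.** *If $Y$ is a noetherian scheme of dimension at most one, then $H^2(Y,\mathbb G_m)\to\prod_{y\in Y}\operatorname{Br}(\kappa(y))$ is injective.*

*Proof.* Since $\mathbb G_m$ is smooth, we may use étale cohomology. Let $\rho$ be the morphism from the étale site of $Y$ to its Nisnevich site.

A henselian local ring has trivial Picard group, and its $H^2(-,\mathbb G_m)$ is the Brauer group of its residue field [Mi, III.3.11]. So $R^1\rho_*\mathbb G_m=0$, and a class vanishing in every residue field maps to zero in $H^0(Y,R^2\rho_*\mathbb G_m)$.

By the Leray spectral sequence, such a class comes from $H^2_{\rm Nis}(Y,\mathbb G_m)$. This group is zero, because Nisnevich cohomological dimension is at most Krull dimension [KS, §1.2]. ∎

The next lemma is the argument by which Dittmann proves completeness in [D, §4].

**Lemma 4.2 (Dittmann).** *Let $[k:k^p]=p$, let $t\in k\setminus k^p$, and let $L/k$ be a field extension with $t\notin L^p$. If $k^\times\to L^\times/L^{\times p}$ is surjective, then $L=k$.*

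*Proof.* Let $z\in L$. The element $1+tz^p$ is nonzero, so $w^p(1+tz^p)\in k$ for some $w\in L^\times$. Write
$$w^p+t(wz)^p=\sum_{r=0}^{p-1}t^ra_r^p,\qquad a_r\in k.$$
The elements $1,t,\dots,t^{p-1}$ are linearly independent over $L^p$. Hence $w=a_0$ and $wz=a_1$, so $z\in k$. ∎

**Theorem 4.3.** *Under the hypotheses of Theorem B, every tower over $X$ has exactly one $k$-point.*

*Proof.* Fix $t\in k\setminus k^p$, so that $k^{1/p}=k(t^{1/p})$. Put $Z_i=(Y_i)_{\rm red}$ and $Z=\varprojlim Z_i=\tilde X_{\rm red}$. The scheme $Z$ is integral. Its function field $M$ is perfect by Proposition 3.3.

**Step 1: dividing divisors by $p$.** We claim that each $Z_i$ has a dense open subset $U_i$ with the following property:

> (∗) If $D$ is a Cartier divisor on $Z_i$ supported in $U_i$, then its pullback to $Z$ is $pD'$ for a Cartier divisor $D'$ supported over the support of $D$.

Take a nonempty affine open $\operatorname{Spec}R\subset Z_i$, with inverse image $\operatorname{Spec}\tilde R\subset Z$. Since $R$ is of finite type over $k=k^p(t)$, we can write $R=R^p[r_1,\dots,r_m]$.

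The ring $\tilde R$ is integral over $R$, so $M=\tilde R\otimes_R\operatorname{Frac}R$. Hence there is a nonzero $e\in R$ such that all $r_a^{1/p}$ lie in $\tilde R[1/e]$. Every element of $R[1/e]$ then has a $p$-th root in $\tilde R[1/e]$. Put $U_i=\operatorname{Spec}R[1/e]$.

If a rational function on $Z_i$ is a unit at a point of $U_i$, its $p$-th root in $M$ is a unit at all points above that point. Define $D'$ over $U_i$ by the $p$-th roots of local equations of $D$. Define it by the equation $1$ over the complement of the support of $D$. These equations agree up to units on overlaps, which proves (∗).

**Step 2: the groups $\operatorname{Pic}(\tilde X)$ and $\operatorname{Pic}(Z)$ are isomorphic and uniquely $p$-divisible.**

Let $\mathcal N_i$ be the nilradical of $\mathcal O_{Y_i}$. The sheaf $1+\mathcal N_i$ is killed by a power of $p$. Its Zariski $H^2$ vanishes because $\dim Y_i=1$. So $\operatorname{Pic}(Y_i)\to\operatorname{Pic}(Z_i)$ is surjective with $p$-primary torsion kernel.

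The same holds in the limit. By Lemma 2.4(a), the map $\operatorname{Pic}(\tilde X)\to\operatorname{Pic}(Z)$ is an isomorphism, and these groups have no $p$-torsion.

A line bundle on $Z_i$ is trivial near the finite set $Z_i\setminus U_i$. It is therefore represented by a divisor supported in $U_i$. By (∗), it becomes divisible by $p$ on $Z$.

**Step 3: there is a point $y\in Z$ with $t\notin\kappa(y)^p$.**

Put
$$B_i=\{z\in Y_i: t\notin\kappa(z)^p\}.$$
These sets form an inverse system. Since $M$ is perfect, $t$ is a $p$-th power in the function field of $Z_i$ for large $i$. Thus $B_i$ is finite for large $i$.

Suppose that some $B_i$ is empty. Choose a nonzero class
$$\beta\in\operatorname{Br}(k)[p]=H^2(k,\mu_p).$$
The field $k^{1/p}$ splits $\beta$: under the Frobenius isomorphism $k^{1/p}\cong k$, restriction of Brauer classes becomes multiplication by $p$. Every residue field of $Y_i$ contains $k^{1/p}$. By Lemma 4.1, $\beta$ vanishes in $H^2(Y_i,\mathbb G_m)$.

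By the Kummer sequence, the image of $\beta$ in $H^2(Y_i,\mu_p)$ is the class of a line bundle. By Step 2, this line bundle becomes a $p$-th power on some $Y_j$. So $\beta$ vanishes in $H^2(Y_j,\mu_p)$, contradicting Lemma 2.4(b).

Thus all $B_i$ are nonempty. An inverse limit of nonempty finite sets is nonempty, so there is a point $y=(y_i)\in\varprojlim B_i$. Since $\kappa(y)=\bigcup_i\kappa(y_i)$, we have $t\notin\kappa(y)^p$. The point $y$ is not generic, so it is closed.

**Step 4: $H^0(Z,\mathcal O)=k$.**

Each $Z_i$ is integral, proper and geometrically connected. Hence $H^0(Z,\mathcal O)$ is a purely inseparable field extension of $k$. If it were larger than $k$, it would contain $k^{1/p}$, since $[k^{1/p}:k]=p$. But it embeds in $\kappa(y)$, which does not contain $t^{1/p}$.

**Step 5: for distinct closed points $z_1,\dots,z_m\in Z$, the diagonal map**
$$k^\times\longrightarrow\prod_{a=1}^m\kappa(z_a)^\times/\kappa(z_a)^{\times p}\tag{3}$$
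**is surjective.**

Let $c_a\in\kappa(z_a)^\times$. Choose $i$ such that the images of the $z_a$ in $Z_i$ are distinct, and their residue fields contain the respective $c_a$. Let $S$ be the union of these images and $Z_i\setminus U_i$.

By the Chinese remainder theorem, there is a unit $f$ of the semilocal ring of $Z_i$ at $S$ with $f(z_a)=c_a$ for all $a$. By (∗), we have $\operatorname{div}(f)=pD'$ on $Z$, where $D'$ is trivial near every $z_a$.

By Step 2, $D'$ is principal, say $D'=\operatorname{div}(h)$. By Step 4, $f=ch^p$ for some $c\in k^\times$. The function $h$ is a unit at each $z_a$, so
$$c_a=c\,h(z_a)^p.$$
This proves surjectivity.

**Conclusion.** Apply (3) to the single point $y$ from Step 3. Lemma 4.2 gives $\kappa(y)=k$, so $\tilde X(k)\ne\varnothing$.

If there were two distinct $k$-points, (3) would make the diagonal map $k^\times\to(k^\times/k^{\times p})^2$ surjective. But $(1,t)$ is not in its image. ∎

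Together with Lemma 2.2, this proves Theorem B. It also proves Theorem A for $k=\mathbb F_q(\!(t)\!)$. Indeed, this field has $[k:k^p]=p$, $k^{p^\infty}=\mathbb F_q$ and $\operatorname{Br}(k)=\mathbb Q/\mathbb Z$.

## 5. Finitely generated fields: proof of Theorem A

Let $k$ be finitely generated over $\mathbb F_p$. We will apply Theorem 4.3 over several purely inseparable extensions whose intersection is $k$. The next two lemmas ensure that the resulting points agree.

**Lemma 5.1.** *For an abelian variety $A/k$, we have $\bigcap_{n\ge1}nA(k^{\rm perf})=0$.*

*Proof.* Let $a$ lie in the intersection. After a finite purely inseparable extension of $k$, we may assume that $a\in A(k)$. Spread $A$ out to an abelian scheme $\mathcal A$ over a smooth $\mathbb F_p$-algebra $R$ with fraction field $k$.

A rational section of an abelian scheme over a regular noetherian base extends to the whole base [BLR, §8.4, Corollary 6]. Each $R^{1/p^r}$ is regular, so $a\in\mathcal A(R)$ and $A(k^{\rm perf})=\mathcal A(R^{\rm perf})$.

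For a maximal ideal $\mathfrak m$, the map from $R$ to the finite field $R/\mathfrak m$ extends to $R^{\rm perf}$. We obtain a homomorphism from $A(k^{\rm perf})$ to the finite group $\mathcal A(R/\mathfrak m)$. It kills $a$, since $a$ is divisible by every integer. Thus $a$ vanishes at all closed points of $\operatorname{Spec}R$, and $a=0$. ∎

**Lemma 5.2.** *For every tower over a hyperbolic curve $X/k$, the set $\tilde X(k^{\rm perf})$ has at most one element.*

*Proof.* Let $y,y'$ be two such points, with images $c,c'$ in the smooth curve $C_i=Y_i/G_i^0$. Let $A$ be the Jacobian of $C_i$.

Over $k^{\rm perf}$, apply Lemmas 2.3 and 2.4(c) to the composite of $Y_i\to C_i$ with the Abel–Jacobi embedding based at $c$. This shows that $[c'-c]$ lies in $nA(k^{\rm perf})$ for every $n$. Lemma 5.1 gives $c=c'$.

Since $Y_i\to C_i$ is universally injective, $y$ and $y'$ have the same image in $Y_i(k^{\rm perf})$. This holds for all $i$, so $y=y'$. ∎

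*Proof of Theorem A.* Let $X/k$ be non-isotrivial, and consider a tower over $X$. Choose $u\in k_X$ transcendental over $\mathbb F_p$. The field $k^{p^\infty}$ is finite, so $u=t^{p^m}$ for some $m\ge0$ and $t\in k\setminus k^p$.

Extend $t$ to a $p$-basis $t,t_2,\dots,t_d$ of $k$, and put $t_1=t-t_2-\dots-t_d$. Then $t_1,\dots,t_d$ is a $p$-basis, hence a separating transcendence basis over $\mathbb F_p$. Define
$$K_j=k\bigl(t_i^{1/p^\infty}:i\ne j\bigr)\subset k^{\rm perf},\qquad 1\le j\le d.$$

The monomials $\prod t_i^{\alpha_i}$, with $\alpha_i\in\mathbb Z[1/p]\cap[0,1)$, form a $k$-basis of $k^{\rm perf}$. Those with $\alpha_j=0$ span $K_j$. Therefore
$$\bigcap_jK_j=k.\tag{4}$$

We check the hypotheses of Theorem B over $K_j$. This field is finite and separable over $\Lambda_j(t_j)$, where $\Lambda_j=\mathbb F_p(t_i:i\ne j)^{\rm perf}$. So $[K_j:K_j^p]=p$, with $p$-basis $t_j$. Since $t-t_j\in K_j^p$, we have $t\notin K_j^p$. Hence $u\notin K_j^{p^\infty}$.

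For the Brauer group, choose a place $v$ of the one-variable function field $K_j/\Lambda_j$. Its residue field is the perfect closure of a finitely generated field. It thus has a finite field of constants, and so has a cyclic extension of degree $p$.

Lift an Artin–Schreier equation for that extension. This gives a cyclic extension of $K_j$ of degree $p$ in which $v$ is inert. A uniformiser at $v$ is not a norm from it. The associated cyclic algebra is a nonzero element of $\operatorname{Br}(K_j)[p]$.

By Lemma 2.3 and Theorem 4.3, each $\tilde X(K_j)$ is nonempty. By Lemma 5.2, the points so obtained define the same morphism $\operatorname{Spec}k^{\rm perf}\to\tilde X$. The residue field of its image lies in every $K_j$, so it equals $k$ by (4).

Thus $\tilde X(k)$ is nonempty. It has exactly one element by Lemma 5.2, and Lemma 2.2 completes the proof. ∎

## 6. Isotrivial curves: proof of Theorem C

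Étale sections over finite fields exist because their Galois groups are free profinite. We use this familiar fact to construct a section of the full Nori gerbe over $k$.

After a finite extension, write $X=X_0\otimes_{\mathbb F_q}k$, where $\mathbb F_q$ is algebraically closed in $k$. We may take $q$ so large that the Weil bounds give
$$\#\mathbf{Pic}^1_{X_0}(\mathbb F_q)\ge(\sqrt q-1)^{2g}>q+1+2g\sqrt q\ge\#X_0(\mathbb F_q).$$
Choose $a\in\mathbf{Pic}^1_{X_0}(\mathbb F_q)\setminus X_0(\mathbb F_q)$. Pull back the Lang isogeny $\operatorname{Frob}_q-1$ of the Jacobian along $x\mapsto x-a$. This gives a geometrically connected finite étale cover $C_0\to X_0$ with $C_0(\mathbb F_q)=\varnothing$.

Choose a splitting of $\pi_1(C_0)\to\widehat{\mathbb Z}$. The open subgroups containing its image define geometrically connected covers $C_i\to C_0$. Their limit $C_\infty$ becomes the universal étale cover over $\overline{\mathbb F}_q$.

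We have $C_\infty(k)=\varnothing$. A $k$-point over a closed point of $C_0$ would give an $\mathbb F_q$-point of $C_0$. A $k$-point over the generic point would embed an infinite algebraic extension of $\mathbb F_q(C_0)$ in the finitely generated field $k$, which is impossible.

Put $W=C_\infty^{\rm perf}\otimes_{\mathbb F_q}k$. This is an inverse limit of smooth, proper, geometrically connected $k$-curves. So $H^0(W_R,\mathcal O)=R$ for every $k$-algebra $R$. The scheme $W_{\bar k}$ is perfect. It is also simply connected, by invariance of the étale fundamental group of a proper variety under extension of algebraically closed fields.

**Claim.** *For every finite gerbe $\Gamma/k$, the functor $\Gamma(k)\to\Gamma(W)$ is an equivalence.*

The Isom schemes of $\Gamma$ are affine, so $\Gamma(R)\to\Gamma(W_R)$ is fully faithful for every $k$-algebra $R$.

For essential surjectivity, write $\Gamma_{\bar k}=BG$. A $G$-torsor over $W_{\bar k}$ reduces to $G^0$ by simple connectedness. A $G^0$-torsor is a finite universal homeomorphism, so it has a section over the perfect scheme $W_{\bar k}$. Hence every object of $\Gamma(W)$ comes from $\Gamma(\bar k)$ after base change. Full faithfulness supplies a descent datum on this object of $\Gamma(\bar k)$, and descent proves the claim.

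By the claim, $W\to X\to\Pi_{X/k}$ factors through a section $s$. Suppose that $s\cong s_x$ for some $x\in X(k)$.

Each cover $(C_i)_k\to X$ is classified by a morphism to the classifying stack of a symmetric group, which factors through $\Pi_{X/k}$. Its pullback to $W$ is therefore $W\times_kT_i$, where $T_i$ is its fibre over $x$. This pullback has a section, because $W$ maps to $C_i$. Since $H^0(W,\mathcal O)=k$, it follows that $T_i(k)\ne\varnothing$.

The inverse limit of the nonempty finite sets $T_i(k)$ gives a point of $C_\infty(k)$, a contradiction. So $s$ does not come from a rational point. ∎
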